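\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\title[Optimal long-time bounds for 3d Ricci flow]{Optimal curvature and diameter bounds for 3 dimensional Ricci flow at large times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bamler proved that the curvature of a 3 dimensional Ricci flow with surgery is eventually bounded by $Ct^{-1}$, for a non-explicit constant $C$ that may depend on the flow. We show that the sectional curvatures are bounded in absolute value by $(\frac12+o(1))t^{-1}$, which is optimal, and that every 2 dimensional blow-down limit is a hyperbolic orbifold of finite area. We also show that the diameter is $O(\sqrt t\log t)$. This rate is attained on manifolds of type $\IH^2\times\IR$ and $\td{SL}(2,\IR)$, so the expected bound $O(\sqrt t)$ for geometric manifolds is false.
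\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}
In this paper we find the optimal form of the large-time curvature and diameter estimates for 3 dimensional Ricci flow. Informally, we prove the following.

\begin{quote}
\textit{Whatever the closed $3$-manifold and the initial metric, at large times the flow satisfies $|{\sec}|\le(\frac12+o(1))t^{-1}$, and each component has diameter $O(\sqrt t\log t)$. Neither bound can be improved.}
\end{quote}

All $3$-manifolds are assumed to be orientable. An \emph{immortal flow} is a smooth Ricci flow $(g_t)_{t\ge T}$ on a closed, connected $3$-manifold. Bamler \cite[Theorem 1.1]{Bam} showed that a Ricci flow with surgery, with normalized initial conditions and sufficiently precise cutoff, has finitely many surgeries and satisfies $|{\Rm}|<Ct^{-1}$ for large $t$. So unless it goes extinct, it ends as a finite union of immortal flows. He also described the geometry at large times \cite[Theorem 1.4]{Bam}, and he asked for the limits of the collapsed pieces, for a diameter bound and for the sharp curvature constants \cite[Questions 1.5--1.9]{Bam}.

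The closest earlier results are as follows. Lott \cite{Lot10} proved that the blow-downs are locally homogeneous expanding solitons if $\diam_tM=O(\sqrt t)$. He recently verified this hypothesis on manifolds of type $\IR^3$, Nil and Sol \cite{Lot26}. On hyperbolic manifolds it follows from Perelman's work \cite{Per}. For warped products over a surface of genus at least $2$, Lott and Sesum \cite{LS} showed that the thick part of the base becomes hyperbolic. The general flow was not understood on manifolds of type $\IH^2\times\IR$ or $\td{SL}(2,\IR)$, even under circle symmetry (see \cite[subsection 1.4]{Lot26}), nor on manifolds with a non-trivial geometric decomposition.

Our first three theorems make no assumption on topology, symmetry or diameter.

\begin{Theorem}\label{Thm:curv}
Let $\MM$ be an immortal flow, or a Ricci flow with surgery as in \cite[Theorem 1.1]{Bam} that exists for all times. Then for every $\varepsilon>0$ there is a $T<\infty$ such that
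\[ |{\sec_t}|\le\big(\tfrac12+\varepsilon\big)t^{-1}\qquad\text{on $\MM(t)$ for all $t\ge T$.} \]
\end{Theorem}

The constant $\frac12$ is attained by the product of a hyperbolic surface and a circle. Theorem \ref{Thm:curv} follows from a description of the blow-down limits.

\begin{Theorem}\label{Thm:limits}
Let $(M,g_t)$ be an immortal flow, let $t_k\to\infty$, and let $x_k\in M$ be points with lifts $\td x_k$ in the universal cover $\td M$. After passing to a subsequence, $(M,t_k^{-1}g_{t_k},x_k)$ converges in the pointed Gromov--Hausdorff sense to a space $X$, the flows $(\td M,t_k^{-1}g_{t_kt},\td x_k)$ converge smoothly to a complete Ricci flow $(N,(g^\infty_t)_{t>0})$, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\dim X=3$, and $g^\infty_t$ has constant curvature $-\frac1{4t}$.
\item $X$ is a complete $2$-orbifold of finite area and constant curvature $-\frac12$, and $g^\infty_t$ is locally the product of a line and a surface of curvature $-\frac1{2t}$.
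\item $\dim X\le1$, $N=\IR^2\times\IR$, and $g^\infty_t$ is invariant under the translations of $\IR^2$ and satisfies $|{\sec}|\le\frac1{2t}$.
\end{enumerate}
\end{Theorem}

Case (b) confirms the prediction made after \cite[Question 1.8]{Bam}. We do not claim that the orbifold is independent of the subsequence.

\begin{Theorem}\label{Thm:diam}
For every immortal flow there is a $C<\infty$ such that $\diam_tM\le C\sqrt t\log t$ for large $t$.
\end{Theorem}

Bamler \cite[Question 1.7]{Bam} asked whether the diameter is $O(\sqrt t)$ when $M$ consists of a single geometric piece, and Lott \cite{Lot10,Lot26} suggested that it should be. We disprove this for both of the geometries that remained open.

\begin{Theorem}\label{Thm:example}
Let $M$ be any principal circle bundle over the closed orientable surface of genus $2$. Then there are an immortal flow on $M$ and a $c>0$ such that
\[ \diam_tM\ge c\sqrt t\log t\qquad\text{for large $t$.} \]
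If the bundle is trivial, the flow can be chosen such that also
\[ \liminf_{t\to\infty}\ t\min_{|v|_t=1}\Ric_t(v,v)<-\tfrac12 . \]
\end{Theorem}

So the flow can develop long necks along tori that do not belong to the minimal geometric decomposition. This answers Questions 1.6 and 1.7 of \cite{Bam} in the negative. Question 1.9 of \cite{Bam} proposes the asymptotic bounds $-\frac12\le t\sec\le\frac14$ and $-\frac12\le t\Ric\le\frac16$. By our results the lower sectional bound is true and the lower Ricci bound is false. We have not settled the two upper bounds.

\begin{Question}
Does every immortal flow satisfy $t\sec\le\frac14+o(1)$ and $t\Ric\le\frac16+o(1)$?
\end{Question}

Only limits of type (c) are in doubt. Their symmetry alone cannot decide the matter: the product of a line with the soliton $\frac{2t}{t^2+x^2}(dx^2+dy^2)$ of Topping and Yin \cite{TY} is $\IR^2$-invariant and has curvature $+\frac1{2t}$ at $x=0$.

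\subsection{Outline of the proofs}
By Bamler's results, a collapsed limit has either an $\IR^2$-symmetry, or one Killing field and a base orbifold of area $O(t)$.

In the second case the base may be non-compact and the fibration may be twisted. We use the density of Lott's version \cite{Lot10} of the expander entropy of \cite{FIN}. Instead of coupling it to the conjugate heat equation, we let the weight solve a damped \emph{forward} heat equation. Forward weights appear in the study of weighted scalar curvature; see Streets \cite{Str} and the references there. The damping makes a weighted area monotone. This area is bounded from below in terms of the total curvature of the base, and it attains the bound as $t\to0$. So it is constant, and rigidity follows.

In the first case we prove a sharp matrix inequality for the shape operator of the orbits. For diagonal metrics it reduces to List's scalar curvature bound \cite{Lis}. The evolution equations are unchanged when the shape operator changes sign, a form of T-duality, and this makes the estimate two-sided.

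For Theorem \ref{Thm:diam} we average the metric over short tori and restart at geometrically spaced times, as Lott \cite{Lot26} does for torus bundles. The difficulty is that the errors are integrated over necks of unbounded length. Our matrix inequality shows that the integral of the diameter of the tori stays bounded, and this integral controls all errors.

In Theorem \ref{Thm:example} the fibers have slightly different lengths on the two sides of a short separating geodesic of the base. The mismatch pinches the geodesic so fast that the lengths never equalize. To prove this we combine an energy identity from \cite{LS} with the fact that a hyperbolic surface of genus $2$ has at most one small positive eigenvalue.

\subsection{Structure of the paper}
Section \ref{sec:limits} constructs the limits. Sections \ref{sec:circle} and \ref{sec:torus} treat the two kinds of symmetry and prove Theorems \ref{Thm:curv} and \ref{Thm:limits}. Section \ref{sec:diam} proves Theorem \ref{Thm:diam}. Section \ref{sec:example} proves Theorem \ref{Thm:example} and uses only notation from the earlier sections.

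\section{Blow-down limits}\label{sec:limits}
By \cite[Theorem 1.1, Corollary 1.2]{Bam} it suffices to consider an immortal flow with $|{\Rm}|\le Ct^{-1}$. Put $\hat g_t=t^{-1}g_t$. By Shi's estimates, all curvature derivatives of $\hat g_t$ are bounded for large $t$.

If $M$ is hyperbolic, then $\hat g_t$ converges to a metric of curvature $-\frac14$ \cite[Theorem 1.4(a)]{Bam}. If $M$ has type $\IR^3$, Nil or Sol, then by \cite[Theorem 1.1]{Lot26} the diameter of $\hat g_t$ is bounded, the limit $X$ has dimension at most $1$, and the lifted blow-downs converge to the flat, Nil or Sol soliton. These solitons are $\IR^2$-invariant and have $|{\sec}|\le\frac1{4t}$. So Theorems \ref{Thm:curv}--\ref{Thm:diam} hold in these cases, and we exclude them until the end of Section \ref{sec:diam}. In all other cases we have the following.

\begin{Proposition}[{\cite[Theorem 1.4(e)]{Bam}}]\label{Prop:Bam}
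The manifold $M$ is aspherical. There are $A_0<\infty$, a function $\varepsilon(t)\to0$ and, for each $\mu>0$, constants $D(\mu),T(\mu)$ with the following property. For $t\ge T$ there are a metric $g'$ that is $\mu$-close to $\hat g_t$ in $C^{[1/\mu]}$, and a decomposition of $M$ along incompressible tori into disjoint \emph{necks} and at most $D$ \emph{cores}, such that:
\begin{enumerate}[label=(\roman*)]
\item A neck is $T^2\times I$ or a twisted $I$-bundle over the Klein bottle, and it has diameter $>\mu^{-1}$. On the neck, or on its double cover, $g'$ is $T^2$-invariant with orbits of diameter $<\mu$.
\item A core has diameter $\le D$ and is hyperbolic or Seifert. A hyperbolic core is $\varepsilon(t)$-close to a truncated hyperbolic piece of $M$, scaled to curvature $-\frac14$.
\item On a Seifert core, $g'$ is $\varepsilon(t)$-close to $\hat g_t$. The fibers are orbits of a local $g'$-isometric circle action, and they have length $\le\varepsilon(t)$ and geodesic curvature $\le D$. The base orbifold has curvature bounded by $D$ and area between $D^{-1}$ and $A_0$.
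\end{enumerate}
\end{Proposition}

We call this the $\mu$-decomposition at time $t$, and we record two consequences.

On the universal cover of a neck, which embeds in $\td M$, we can write $g'=dy^2+G_{ij}(y)dx^idx^j$. The shape operator of the orbits solves a Riccati equation with bounded curvature term. So it is bounded, independently of $\mu$, at distance $\ge1$ from the boundary. If $y_0$ has distance $\ge2$ from the boundary and from the Klein bottle, if there is one, we normalize $G(y_0)$ to be the identity and call $\IR^2\times(y_0-1,y_0+1)$ a \emph{standard chart}. In such a chart $g'$ and $\hat g_t$ are uniformly equivalent to the Euclidean metric. Their derivatives up to any fixed order are bounded independently of small $\mu$. The deck transformations that move the center by less than a small fixed distance are translations, and they generate a lattice in $\IR^2$ of covering radius $O(\mu)$.

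On a Seifert core, the generator $\xi$ of the circle action satisfies $|\nabla\xi|\le C(\mu)|\xi|$, by (iii) and O'Neill's formula. So all regular fibers have length comparable to one number $\ell$, and the core has volume $\ge c(\mu)\ell$. By volume comparison,
\begin{equation}\label{eq:vol}
\vol B(x,1)\ge c(\mu)\,\ell\qquad\text{for all $x$ in the core.}
\end{equation}

\begin{Lemma}
The injectivity radius of $(\td M,\hat g_t)$ is bounded from below for large $t$.
\end{Lemma}
\begin{proof}
Fix a small $\mu$. It is enough to bound $\vol B(\td x,2)$ from below. This is clear over hyperbolic cores. Over necks it follows from the standard charts and volume comparison. A regular fiber of a Seifert core has infinite order in $\pi_1(M)$. So there $B(\td x,2)$ covers each point of $B(x,1)$ at least $c/\ell$ times, and we use \eqref{eq:vol}.
\end{proof}

By Hamilton's compactness theorem \cite{Ham} and equivariant convergence \cite[section 3]{FY}, the limits in Theorem \ref{Thm:limits} exist. Moreover, the deck groups subconverge to a closed group $\GG$ of isometries of all the metrics $g^\infty_t$, and $X=(N,g^\infty_1)/\GG$. The collection of pointed limits $(N,g_t^\infty,\GG)$ is invariant under change of basepoint and parabolic rescaling. By a diagonal argument it is sequentially compact.

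\begin{Proposition}\label{Prop:tri}
Every limit is of one of the following types.
\begin{enumerate}[label=(\alph*)]
\item $\GG$ is discrete and $g^\infty_t$ has curvature $-\frac1{4t}$.
\item The Lie algebra of $\GG$ is spanned by a nowhere vanishing Killing field $\xi$ with $|\nabla\xi|\le Ct^{-1/2}|\xi|$. The orbifold $N/\GG$ has area $\le A_0t$ at time $t$.
\item $N=\IR^2\times\IR$, and the identity component $\GG^0$ is the group of translations of $\IR^2$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose first that there are $R<\infty$ and, along a subsequence, $\mu_k\to0$ such that the $\hat g_{t_k}$-ball $B(x_k,R)$ meets a neck of the $\mu_k$-decomposition. The lifted necks give an open subset $\IR^2\times I\subset N$, with $I$ an unbounded interval. Every translation of $\IR^2$ is a limit of lattice translations, so it extends to an element of $\GG$. By the description of standard charts, all elements of $\GG$ near the identity arise in this way. Hence $\GG^0\cong\IR^2$. This group acts properly and has no non-trivial compact subgroup, so it acts freely. The quotient is a $1$-manifold that contains $I$, hence a line. This is (c).

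Otherwise, for each $R$ there is a $\mu$ such that $B(x_k,R)$ lies in a core of the $\mu$-decomposition for large $k$. If for some $R$ this core is hyperbolic infinitely often, then the sequence does not collapse, and (a) holds by \cite[subsection 7.1]{Per}.

So assume that the cores are Seifert, and let $R$ be large. Lift the generators of the circle actions and normalize them to have length $1$ at $\td x_k$. They subconverge to a nowhere vanishing Killing field $\xi$ on the $R$-ball in $N$. Its flow is a limit of powers of the fiber class, so $\xi$ extends to an element of the Lie algebra of $\GG$. Since the fibers shrink to points, the $R/4$-ball in $X$ is the limit of balls in the base orbifolds. These have bounded curvature, and by \eqref{eq:vol} they do not collapse. So $\dim X=2$, and the $R/4$-ball has area $\le A_0$ by continuity of area \cite[Theorem 10.8]{BGP}. It follows that $\dim\GG=1$. As $R$ is arbitrary, $\xi$ has no zeros and $\area X\le A_0$. Applying this to the parabolic rescalings of the limit gives the area bound at all times.

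We have now seen that, in every limit, a non-zero element of the Lie algebra of $\GG$ has no zeros. Suppose that $\sqrt t\,|\nabla\xi|/|\xi|$ were unbounded in case (b). Recenter and rescale along a sequence of points where it tends to infinity, and normalize $|\nabla\xi|=1$ at these points. By compactness we obtain a limit whose Lie algebra contains a non-zero field that vanishes at the basepoint. This is a contradiction.
\end{proof}

\section{Limits with one Killing field}\label{sec:circle}
Let $g_t$ be a $3$ dimensional Ricci flow with a nowhere vanishing Killing field $\xi$. Locally we write
\[ g=h+e^{2u}\vartheta^2,\qquad\vartheta(\xi)=1,\qquad e^ud\vartheta=2\omega\,dA,\qquad p=|\nabla u|^2. \]
Here $h$ is the quotient metric, with area form $dA$, Gauss curvature $K$ and Laplacian $\Delta$. On invariant functions, $\Delta_g=\Delta+\langle\nabla u,\nabla\,\cdot\,\rangle$. The Riemannian submersion formulas give
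\begin{equation}\label{eq:ric}
\begin{split}
\Ric|_{\xi^\perp}&=(K-2\omega^2)h-\nabla^2u-du\otimes du,\\
e^{-2u}\Ric(\xi,\xi)&=2\omega^2-\Delta u-p.
\end{split}
\end{equation}
In this section $\square=\partial_t-\Delta_g$. By \eqref{eq:ric} we have $\square u=-2\omega^2$.

\begin{Proposition}\label{Prop:circle}
In case (b) of Proposition \ref{Prop:tri}, the field $\xi$ is parallel and $K=-\frac1{2t}$.
\end{Proposition}
\begin{proof}
Call a $\GG$-invariant tensor \emph{controlled} if it and all its derivatives satisfy scale-invariant bounds on $N\times(0,\infty)$. The bound on $\nabla\xi$, the identity $\nabla^2\xi=\Rm*\,\xi$ and Shi's estimates show that $du$, $t\omega^2$ and $tK$ are controlled.

All integrals are taken over $N/\GG$. This orbifold is complete and has finite area, so a cutoff argument justifies integration by parts for controlled quantities. In particular, since the variation of $K\,dA$ is a divergence, the number
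\[ b=-2\int K\,dA \]
does not depend on $t$.

\medskip\noindent\emph{Step 1: a non-negative density.}
Solve $\square v=2t\omega^2$ with $v=0$ at time $t_0>0$. The solution that is bounded on finite time-intervals is $\GG$-invariant and satisfies $0\le v\le Ct$. Let $t_0\to0$ and put $\psi=v/t$. By interior estimates we obtain a controlled function with
\[ \psi\ge0,\qquad\square\psi=2\omega^2-\psi/t. \]
Put $\phi=u+\psi$, so that $\square\phi=-\psi/t$. Define $\Ric_\phi=\Ric+\nabla_g^2\phi$ and $R_\phi=R+2\Delta_g\phi-|\nabla\phi|^2$. By \eqref{eq:ric},
\begin{equation}\label{eq:Rphi}
\begin{split}
R_\phi&=2K-p-2\omega^2+2\Delta\psi-|\nabla\psi|^2,\\
\langle\Ric_\phi,h\rangle&=2K-p-4\omega^2+\Delta\psi.
\end{split}
\end{equation}
The standard evolution equations for $R$, $\Delta_g\phi$ and $|\nabla\phi|^2$ add up to
\begin{align*}
\square R_\phi&=2|{\Ric_\phi}|^2+2\Delta_g\square\phi-2\langle\nabla\phi,\nabla\square\phi\rangle\\
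&=2|{\Ric_\phi}|^2-\tfrac2t\big(\Delta\psi-|\nabla\psi|^2\big).
\end{align*}
Consider the controlled functions
\[ Y=tR_\phi+1-\psi,\qquad Q=2t^2\Big|{\Ric_\phi}+\frac h{2t}\Big|^2+2t\omega^2 . \]
Completing the square with the help of \eqref{eq:Rphi} and $|h|^2=2$, we get
\begin{equation}\label{eq:Y}
t\,\square Y=Q-Y.
\end{equation}
So $\square(tY)\ge0$. Since $tY\to0$ uniformly as $t\to0$, the maximum principle gives $Y\ge0$.

\medskip\noindent\emph{Step 2: the weighted area.}
Let $dm=t^{-1}e^{-\psi}dA$ and $m(t)=\int dm\le A_0$. By \eqref{eq:ric}, $\partial_t\,dA=(\Delta u+p+4\omega^2-2K)dA$. Integrating by parts, we find for every controlled function $f$ that
\begin{equation}\label{eq:transport}
t\frac d{dt}\int f\,dm=\int(t\,\square f-Yf)\,dm.
\end{equation}
Taking $f=1$ shows that $m$ is non-increasing. On the other hand, integrating the definition of $Y$ against $dA$ gives
\begin{equation}\label{eq:gap}
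m(t)-b=\int\big(Y+e^{-\psi}-1+\psi\big)\frac{dA}t+\int\big(p+2\omega^2+|\nabla\psi|^2\big)dA\ \ge\ 0.
\end{equation}

\medskip\noindent\emph{Step 3: the limit $t\to0$.}
Integrate \eqref{eq:transport} against $dt/t$ over $(0,1)$, for $f=1$, $f=Y$ and $f=\psi$ in turn. Each time the left-hand side is bounded. Using \eqref{eq:Y}, the boundedness of $Y$ and $2t\omega^2\le Q$, we find successively that $Y$, $Q$ and $\psi$ are integrable with respect to $dm\,dt/t$. So there are $t_i\to0$ at which
\[ \int(Y+Q+\psi)\,t^{-1}dA\longrightarrow0. \]
Rescale so that $t_i=1$. Integration by parts gives
\[ \int\big(|\nabla\psi|^2+|\nabla^2\psi|^2\big)dA\le C\int\psi\,dA\longrightarrow0. \]
On $\xi^\perp$, the trace-free part of $\Ric_\phi+\frac12h$ equals that of $\nabla^2\psi-du\otimes du$. The trace-free part of $du\otimes du$ has norm $p/\sqrt2$. Hence $\int p^2dA\to0$, and so $\int p\,dA\to0$.

Thus every term in \eqref{eq:gap} tends to $0$, which means $m(t_i)\to b$. Since $m$ is non-increasing and $m\ge b$, we have $m\equiv b$. Now \eqref{eq:gap} forces $p=\omega=\psi=Y=0$. So $\xi$ is parallel and $2tK+1=0$.
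\end{proof}

\section{Limits with two Killing fields}\label{sec:torus}
Consider an $\IR^2$-invariant Ricci flow on $\IR^2\times\IR$. Let $ds$ be the length element on the quotient line and $G$ the Gram matrix of the two Killing fields. Put
\[ A=\tfrac12G^{-1}\partial_sG,\qquad V=\partial_sA,\qquad H=\tr A. \]
Here $A$ is the shape operator of the orbits, and both $A$ and $V$ are self-adjoint with respect to $G$. By the Gauss, Codazzi and Riccati equations, the principal sectional curvatures are
\begin{equation}\label{eq:secs}
-\det A\qquad\text{and the two eigenvalues of}\qquad-(V+A^2).
\end{equation}
So the flow gives $\frac12G^{-1}\partial_tG=V+HA$ and $\partial_t\,ds=(\partial_sH+|A|^2)ds$. If we let the points of the line move with velocity $-H\partial_s$, these equations become
\begin{equation}\label{eq:red}
\tfrac12G^{-1}\partial_tG=V,\qquad\partial_t\,ds=|A|^2ds.
\end{equation}
The first of the following two estimates is due to Lott and Sesum \cite{LS}.

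\begin{Proposition}\label{Prop:torus}
Suppose that the flow is complete, is defined for all $t>0$, and has bounded curvature on compact time-intervals. Then
\[ |A|^2\le\frac1{2t}\qquad\text{and}\qquad\pm V+\tfrac12\big(A^2+|A|^2\big)\le\frac1{2t}. \]
In particular, $|{\sec}|\le\frac1{2t}$.
\end{Proposition}
\begin{proof}
By Riccati comparison on the complete line, $A$ is bounded on compact time-intervals. By \eqref{eq:secs}, so is $V$. On endomorphisms we use the metric connection $D_s=\partial_s+[A,\cdot\,]$, $D_t=\partial_t+[V,\cdot\,]$, and we write $\square=D_t-D_s^2$. Note that $D_sA=V$. From \eqref{eq:red} we get
\[ \partial_tA=\partial_sV+2[A,V]-|A|^2A,\qquad[D_t,D_s]=-|A|^2D_s+\big[[A,V],\cdot\,\big]. \]
Therefore $\square A=-|A|^2A$, and
\begin{equation}\label{eq:AV}
\begin{split}
\square(A^2)&=-2|A|^2A^2-2V^2,\\
\square V&=-2|A|^2V-2\langle A,V\rangle A-[A,[A,V]].
\end{split}
\end{equation}
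Taking the trace gives $\square|A|^2=-2|A|^4-2|V|^2$, and the first estimate follows from the maximum principle.

Let $P=V+\frac12(A^2+|A|^2)$. At a point, choose any orthonormal basis and write
\[ A=\begin{pmatrix}a&x\\x&c\end{pmatrix},\qquad V=\begin{pmatrix}b&y\\y&d\end{pmatrix},\qquad A^2=\begin{pmatrix}\alpha&\kappa\\\kappa&\beta\end{pmatrix},\qquad n=\alpha+\beta. \]
Then $P_{11}=b+\frac12(\alpha+n)$ and $[A,[A,V]]_{11}=2x^2(b-d)-2xy(a-c)$. So \eqref{eq:AV} gives
\[ (\square P)_{11}=-2b^2-2b(\alpha+n)-n(\alpha+n)-d^2-2d\det A-3y^2-2y\kappa. \]
Since $(\det A)^2=\alpha\beta-\kappa^2$, this can be rewritten as
\[ (\square P)_{11}=-2P_{11}^2-\tfrac12\beta^2-(d+\det A)^2-(y+\kappa)^2-2y^2. \]
Hence the largest eigenvalue $\lambda$ of $P$ satisfies $\square\lambda\le-2\lambda^2$ in the barrier sense. The maximum principle, started at a time $t_0\to0$, gives $\lambda\le\frac1{2t}$.

This computation used only \eqref{eq:AV}. With the connection kept fixed, those equations also hold for the pair $(-A,-V)$. So the estimate holds with the other sign as well.

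Finally, $0\le A^2\le|A|^2$ gives $-\frac1{2t}\le V+A^2\le\frac1{2t}$. Also $|{\det A}|\le\frac12|A|^2\le\frac1{4t}$. The curvature bound now follows from \eqref{eq:secs}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm:limits} and \ref{Thm:curv}]
Theorem \ref{Thm:limits} follows from Propositions \ref{Prop:tri}, \ref{Prop:circle} and \ref{Prop:torus}. If Theorem \ref{Thm:curv} failed, there would be $t_k\to\infty$ and points $x_k$ in one component with $t_k|{\sec}|>\frac12+\varepsilon$ on some plane at $(x_k,t_k)$. But every limit in Theorem \ref{Thm:limits} has $|{\sec}|\le\frac12$ at time $1$.
\end{proof}

\section{The diameter bound}\label{sec:diam}
\begin{proof}[Proof of Theorem \ref{Thm:diam}]
We will fix a small $\mu$. Constants written as $C$ or $O(\cdot)$ depend only on the flow. Constants written as $C_\mu$ may also depend on $\mu$.

\medskip\noindent\emph{Step 1: averaging.}
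For large $n$ let $g^n_t=2^{-n}g_{2^nt}$, $t\in[1,2]$, and take the $\mu$-decomposition at time $2^n$. Remove from the necks the $2$-neighborhoods of their boundaries and of their Klein bottles. What remains is $T^2\times I^n$, where $I^n$ is a disjoint union of intervals. Every neck contains a unit ball close to a core, so volume comparison bounds the number of intervals by $C_\mu$. The complement of $T^2\times I^n$ has at most $C_\mu$ components, each of diameter $\le C_\mu$.

Let $\bar g_t$ be the average of $g^n_t$ under the $T^2$-action. Define $ds,G,A,V,H$ using $\bar g_t$, and let $\delta\le C\mu$ be the intrinsic diameter of the flat orbits, a function on $I^n\times[1,2]$. In a standard chart, the coefficients of $g^n_t$ are bounded in $C^{20}$ and periodic under a lattice of covering radius $O(\delta)$. Hence
\begin{equation}\label{eq:avg}
\bar g_t=g^n_t+O(\delta),\qquad\partial_t\bar g_t=-2\Ric_{\bar g_t}+O(\delta)\qquad\text{in $C^{10}$.}
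\end{equation}
So, along the moving points of Section \ref{sec:torus}, the equations \eqref{eq:red} and \eqref{eq:AV} hold up to errors $O(\delta)$.

If $\mu$ is small and $n$ is large depending on $\mu$, then
\begin{equation}\label{eq:almost}
t|A|^2\le\tfrac12+\tfrac1{100},\qquad tV+\tfrac t2|A|^2\le\tfrac12+\tfrac1{100}\qquad\text{on $I^n\times[1,2]$.}
\end{equation}
Indeed, counterexamples with $\mu\to0$ and $n\to\infty$ would subconverge, by \eqref{eq:avg} and the first paragraph of the proof of Proposition \ref{Prop:tri}, to a limit of type (c) that violates Proposition \ref{Prop:torus}.

\medskip\noindent\emph{Step 2: two integrals.}
Put $f=t|A|^2-\frac12$ and
\[ J_n(t)=t^{-1}\int_{I^n}\delta\,ds,\qquad F_n(t)=t^{-1/2}\int_{I^n}f_+\,ds. \]
The diameter of a flat torus is monotone and homogeneous in the metric. So along the moving points, $\partial_t\log\delta\le\lambda_{\max}(V)+O(\mu)$. By \eqref{eq:almost}, for small $\mu$,
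\[ t\,\partial_t\log\big(t^{-1}\delta\,ds\big)\le\big(\tfrac12+\tfrac1{100}-\tfrac t2|A|^2\big)+t|A|^2-1+O(\mu)\le-\tfrac15. \]
In the same way,
\[ t(\partial_t-\partial_s^2)f\le-f-2f^2+O(\delta),\qquad t\,\partial_t\log\big(t^{-1/2}ds\big)=f+O(\delta). \]
Integrate over $I^n$, using Kato's inequality for $f_+$. Each endpoint contributes a bounded term, because $f$, $\partial_sf$ and the velocity $H$ are bounded. We obtain
\begin{equation}\label{eq:JF}
tJ_n'\le-\tfrac15J_n+C_\mu,\qquad tF_n'\le-F_n+CJ_n+C_\mu.
\end{equation}

\medskip\noindent\emph{Step 3: changing the decomposition.}
The metric $\frac12g^n_2=g^{n+1}_1$ carries two families of tori. We claim that
\begin{equation}\label{eq:restart}
\begin{split}
J_{n+1}(1)&\le(1+C\mu)J_n(2)+C_\mu,\\
F_{n+1}(1)&\le(1+C\mu)F_n(2)+CJ_n(2)+C_\mu.
\end{split}
\end{equation}
Discard the part of $I^{n+1}$ whose tori come within distance $1$ of the complement of $T^2\times I^n$. By Step 1 it has length $\le C_\mu$. At every remaining point we have two standard charts. Their lattices are the same group of deck transformations, namely the one generated by the elements of small displacement.

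For an element $\gamma$ of small displacement, consider the vector field $z\mapsto\exp_z^{-1}(\gamma z)$ of the metric $g_1^{n+1}$. It does not depend on the chart. In a chart in which $\gamma$ is the translation by $v$, it equals $v+O(|v|^2)$ in $C^2$. Apply this to a reduced basis $v_1,v_2$ of the first lattice. These vectors have length $O(\delta)$ and their angle is bounded away from $0$ and $\pi$. The corresponding translation fields $v_i'$ of the second chart then satisfy $v_i'=v_i+O(\delta|v_i|)$ in $C^2$.

Consequently the tangent planes of the two families of tori agree up to $O(\delta)$ in $C^1$, and their Gram matrices agree up to a factor $1+O(\delta)$. Together with \eqref{eq:avg}, this shows that the two values of $f$ differ by $O(\delta)$. It also shows that the two normalized diameters, and the two normalized length elements along a normal curve of the second family, agree up to a factor $1+O(\mu)$. Such a curve crosses the tori of the first family monotonically, and integrating along it gives \eqref{eq:restart}.

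Now fix $\mu$ so small that $(1+C\mu)2^{-1/5}<1$. Then \eqref{eq:JF} and \eqref{eq:restart} show first that $J_n$, and then that $F_n$, is bounded on $[1,2]$ independently of $n$. From here on, all constants are independent of $n$.

\medskip\noindent\emph{Step 4: distances.}
For a fixed interval $I'\subset I^n$, let $L_t(I')$ be its length with respect to $t^{-1}\bar g_t$. At fixed points we have $\partial_t\,ds=(\partial_sH+|A|^2+O(\delta))ds$, so
\[ t\tfrac d{dt}L_t(I')\le C+F_n+CJ_n\le C. \]
By \eqref{eq:avg}, the shortest path across $T^2\times I'$ has $t^{-1}g^n_t$-length $L_t(I')+O(J_n)$.

Given $x,x'\in M$, form a graph as follows. Its vertices are the components of the complement of $T^2\times I^n$, and the tori through $x$ and $x'$ if these points lie in $T^2\times I^n$. Its edges are the intervals between them, with lengths $L_t$. The graph has bounded size, and its vertices are sets of bounded diameter. So for $t\in[1,2]$, the $t^{-1}g^n_t$-distance from $x$ to $x'$ differs from the graph distance by a bounded amount. It follows that
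\[ \diam(M,\hat g_{2^nt})\le\diam(M,\hat g_{2^n})+C\qquad\text{for $t\in[1,2]$.} \]
Summing over $n$ proves the theorem.
\end{proof}

\section{Flows with large diameter}\label{sec:example}
We now prove Theorem \ref{Thm:example}. Let $M\to\Sigma$ be the given bundle. We consider invariant metrics $g=h+e^{2u}\vartheta^2$, in the notation of Section \ref{sec:circle}, and we start the flow at $t=1$.

After pulling back by the flow of $-\nabla u$, the Ricci flow takes the form (see \cite[section 4]{Lot10})
\begin{gather*}
\partial_th=(4\omega^2-2K)h+2\,du\otimes du,\qquad\partial_tu=\Delta u-2\omega^2,\\
\partial_t(F\,dA)=\operatorname{div}(\nabla F+2F\nabla u)\,dA,\qquad\text{where }d\vartheta=F\,dA.
\end{gather*}
Put $\tau=\log t$ and $\hat h=t^{-1}h$. From now on $K,p,\nabla,\Delta,dA$ refer to $\hat h$, we write $\omega$ for $\sqrt t\,\omega$, and $\square=\partial_\tau-\Delta$. Let
\[ \sigma=2K+1-p. \]
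The equations then give
\begin{equation}\label{eq:sys}
\begin{gathered}
\partial_\tau\hat h=(4\omega^2-2K-1)\hat h+2\,du\otimes du,\qquad\partial_\tau\,dA=(4\omega^2-\sigma)dA,\\
\square u=-2\omega^2,\qquad\square\omega=\big({-\tfrac12}+\sigma-p+2\Delta u-6\omega^2\big)\omega.
\end{gathered}
\end{equation}
The Bochner formula and the variation formula for $K$ yield
\begin{equation}\label{eq:psigma}
\begin{split}
\square p&=p-2p^2-2|\nabla^2u|^2+\mathcal E_1,\\
\square\sigma&=\sigma^2-\sigma+p^2+2(\Delta u)^2+\mathcal E_2,
\end{split}
\end{equation}
where $\mathcal E_1=-4p\omega^2-4\langle\nabla u,\nabla\omega^2\rangle$ and $\mathcal E_2=-4\Delta\omega^2-8K\omega^2-\mathcal E_1$. For $\omega=0$ these are List's equations \cite{Lis}; see also \cite[(2.15), (2.16)]{LS}.

\subsection{The initial metric}
There are three small parameters. We choose $\alpha$ first, and then $\ell$ and $\varepsilon$ depending on $\alpha$.

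Let $(\Sigma,h_*)$ be the double of a one-holed torus of curvature $-\frac12$ with geodesic boundary of length $\ell$. Its area is $8\pi$. Let $r$ be the signed distance from this geodesic. By the collar lemma, $r$ is smooth on $\{|r|<3\}$, and this set has area $O(\ell)$. Fix an odd smooth function $\zeta$ with $0\le\zeta'\le1$ and $\zeta=1$ on $[2,\infty)$, and put $u=\alpha\zeta(r)$. Let $h=e^{2\varphi}h_*$, where
\[ 2\Delta_{h_*}\varphi=e^{2\varphi}-1-|du|^2_{h_*}. \]
The constants $0$ and $\frac12\log(1+\alpha^2)$ are a sub- and a supersolution. So there is a solution between them, and it is unique by the maximum principle. The equation says precisely that $\sigma=0$. Finally, let $\vartheta$ be $\varepsilon$ times a connection form whose curvature is a constant multiple of $dA_{h_*}$. At $\tau=0$ we then have
\[ \sigma=0,\quad|u|\le\alpha,\quad p\le\alpha^2,\quad\int p\,dA\le C\ell,\quad\eta_0:=\max|\omega|\le C\varepsilon. \]
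By elliptic estimates on the universal cover of $\Sigma$, all curvature derivatives of the initial metric are bounded independently of the parameters. Put $\eta=\eta_0e^{-\tau/4}$.

\begin{Lemma}\label{Lem:boot}
For suitable parameters the flow is immortal and satisfies
\[ |u|\le2\alpha,\quad p\le\tfrac1{10},\quad-C\eta\le\sigma\le\tfrac1{10},\quad|\omega|\le\eta,\quad|\mathcal E_1|+|\mathcal E_2|\le C\eta. \]
\end{Lemma}
\begin{proof}
Consider the maximal time-interval on which
\[ t|{\sec}|\le1,\qquad|u|\le2\alpha,\qquad p,\,|\sigma|,\,|\omega|\le\tfrac1{10}. \]
On it, Shi's estimates and the identity $\nabla^2\xi=\Rm*\,\xi$ bound all derivatives of $u$ and $\omega$, independently of the parameters. By interpolation, $|\nabla^2u|\le C\sqrt\alpha$ and $|\nabla\omega|^2\le C\max|\omega|$. For small $\alpha$, the coefficient in the equation for $\omega$ is therefore at most $-\frac14$. So $|\omega|\le\eta$ and $|\mathcal E_i|\le C\eta$.

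The maximum principle now gives $|u|\le\alpha+C\eta_0$ and $\sigma\ge-C\eta$. Since $(\Delta u)^2\le2|\nabla^2u|^2$, we also have
\[ \square(\sigma+2p+u^2)\le\sigma^2-\sigma+C\eta\le C\eta. \]
Hence $\sigma+2p+u^2\le3\alpha^2+C\eta_0$. The curvature tensor of $t^{-1}g_t$ is a polynomial in $K,du,\nabla^2u,\omega,\nabla\omega$. So $t|{\sec}|\le\frac12+C\sqrt\alpha$ if $\eta_0\le\alpha^2$. All the assumed inequalities thus hold initially and are strictly improved, and the interval is infinite.
\end{proof}

\subsection{Decay of the energy}
Fix $\alpha$. Constants may now depend on $\alpha$, but not on $\ell$ or $\varepsilon$. Define
\[ U=\int\sigma\,dA,\qquad E=\int p\,dA,\qquad I=\int\big(p^2+2(\Delta u)^2\big)dA. \]
By Gauss--Bonnet, $\area(\Sigma,\hat h)=8\pi+U+E$. By Lemma \ref{Lem:boot}, this area is at most $10\pi$, and $\int|\sigma|\,dA\le U+C\eta$. From \eqref{eq:sys} and \eqref{eq:psigma} we get, as in \cite[Lemma 2.1]{LS},
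\[ (U+E)'=-U+O(\eta),\qquad U'=-U+I+O(\eta), \]
where the prime denotes $d/d\tau$. Therefore
\begin{equation}\label{eq:W}
(U+2E)'\le-|U|-I+C\eta.
\end{equation}
The main point is that the right-hand side also controls $E$.

\begin{Lemma}\label{Lem:key}
There is a $\theta>0$ such that the following holds. If at some time $E+|U|+\eta\le\theta$ and both sets $\{\pm u\ge\alpha/2\}$ have area at least $1$, then
\[ E\le C(|U|+I+\eta). \]
\end{Lemma}
\begin{proof}
We have $K\ge-\frac12(1+C\eta)$. Let $h_0$ be the metric of this constant curvature that is conformal to $\hat h$. Considering the minimum of the conformal factor shows that $h_0\le\hat h$. The two total areas differ by at most $E+|U|+C\eta$.

On a closed surface of genus $2$ and curvature $-1$, the eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ satisfy $\lambda_2>\frac14$ \cite{OR}. So $\lambda_2(h_0)>\frac18$. Choose a polynomial $q$ of degree at most $2$, with coefficient vector of norm $1$, such that $q(u)$ is orthogonal to the first two eigenfunctions of $h_0$. The Dirichlet integral is conformally invariant, so $\int q(u)^2dA_{h_0}\le CE$. As $q(u)$ is bounded, it follows that
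\begin{equation}\label{eq:q}
\int q(u)^2dA\le C(E+|U|+\eta).
\end{equation}
In particular, $|q|\le C\sqrt\theta$ at some point of $[\alpha/2,2\alpha]$ and at some point of $[-2\alpha,-\alpha/2]$. A non-zero polynomial of degree at most $2$ with a root in each of these intervals has no double root. So by compactness, if $\theta$ is small, then $|q|+(q')^2\ge c>0$ on $[-2\alpha,2\alpha]$. Integrating by parts,
\[ cE\le\int\big(|q|+(q')^2\big)p\,dA=\int\big((|q|-qq'')p-qq'\Delta u\big)dA\le C\|q(u)\|_{L^2}\sqrt I. \]
With \eqref{eq:q} this gives $E^2\le C(E+|U|+\eta)I$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:example}}
Let $\chi:\IR\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,\alpha/2]$ and $\chi(\alpha)=1$. Put $N_\pm=\int\chi(\pm u)\,dA$. Initially $N_\pm\ge4\pi-C\ell>3$. By \eqref{eq:sys} and integration by parts,
\[ |N_\pm'|\le C(E+|U|+\eta). \]
As long as $N_\pm\ge1$ and $E+|U|+\eta\le\theta$, Lemma \ref{Lem:key} and \eqref{eq:W} give
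\[ (U+2E)'\le-c(U+2E)+C\eta \]
for some $c\in(0,\frac18)$. Hence
\[ E+|U|+\eta\le C(\ell+\varepsilon)e^{-c\tau},\qquad N_\pm\ge3-C(\ell+\varepsilon). \]
So for small $\ell$ and $\varepsilon$ both conditions persist forever. We have shown that for all $\tau\ge0$,
\begin{equation}\label{eq:final}
\int|\nabla u|^2dA\le Ce^{-c\tau},\qquad\area\{\pm u\ge\alpha/2\}\ge1.
\end{equation}

Using $u$ minus its mean as a test function, we get $\lambda_1(\hat h)\le Ce^{-c\tau}$. By Li and Yau \cite{LY}, a closed surface with $K\ge-1$ and diameter $d$ has $\lambda_1\ge e^{-C(1+d)}$, with a universal $C$. So $\diam(\Sigma,\hat h)\ge c'\tau$ for some $c'>0$ and all large $\tau$. Since $M\to\Sigma$ is a Riemannian submersion, $\diam_tM\ge c'\sqrt t\log t$.

Now let the bundle be trivial. Then $\omega=\eta=0$ and $\sigma\ge0$. The reflection of the double $\Sigma$ preserves the initial metric $h$ and sends $u$ to $-u$. The system \eqref{eq:sys} with $\omega=0$ is invariant under $u\mapsto-u$, so this symmetry persists.

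Suppose that $t\Ric\ge-\frac12-o(1)$. Applying \eqref{eq:ric} at a point and at its mirror image, we get
\[ \pm\nabla^2u+du\otimes du\le\tfrac12\big(\sigma+p+o(1)\big)\hat h. \]
Taking traces gives $|\Delta u|\le\sigma+o(1)$. Adding the two inequalities and evaluating on $\nabla u$ gives $p\le\sigma+o(1)$. By \eqref{eq:psigma} and $\sigma\le\frac1{10}$,
\[ \square\sigma\le4\sigma^2-\sigma+o(1)\le-\tfrac12\sigma+o(1). \]
So $\sigma$, and with it $p$, tends to $0$ uniformly.

For any fixed function $f$, the first equation in \eqref{eq:sys} gives
\[ \big|\partial_\tau(|df|^2dA)\big|\le p\,|df|^2dA. \]
Hence the Dirichlet integral of $u(\cdot,\tau)$ with respect to the \emph{initial} metric is at most $e^{o(\tau)}E(\tau)$, which tends to $0$. But $dA$ is non-increasing, so by \eqref{eq:final} both sets $\{\pm u(\cdot,\tau)\ge\alpha/2\}$ have initial area at least $1$. This contradicts the Poincar\'e inequality for the initial metric, and the proof is complete. \qed

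\end{document}
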